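\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\calo}{\mathcal O}
\newcommand{\Ht}{H_{\mathrm{tr}}}\newcommand{\wC}{\widetilde C}
\newcommand{\Pf}{\operatorname{Pf}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\rk}{\operatorname{rk}}

\title{Hyperk\"ahler manifolds beyond the dimension of O'Grady's examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

A compact K\"ahler manifold is {\em irreducible hyperk\"ahler} if it is simply connected and its holomorphic $2$-forms are the multiples of one symplectic form. Up to deformation, the known manifolds of this kind in dimension $2n\ge4$ are the following.
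\begin{itemize}
\item[(a)] Beauville's two series \cite{Bea}: the Hilbert schemes $S^{[n]}$ of $K3$ surfaces, with $b_2=23$, and the generalized Kummer varieties, with $b_2=7$.
\item[(b)] O'Grady's two examples \cite{OG}, of dimensions $10$ and $6$, with $b_2=24$ and $8$.
\end{itemize}
O'Grady obtained his manifolds by resolving singular moduli spaces of sheaves. Such spaces exist in arbitrarily large dimension, so one could hope for a third series. Kaledin and Lehn \cite{KL} showed that the rank $2$ spaces next in line have no symplectic resolution, and with Sorger \cite{KLS} they treated every rank. That closed one construction. The question behind it stayed open: is there anything besides Beauville's series above dimension $10$?

\bigskip

This question can now be approached through Lagrangian fibrations. By the SYZ theorem \cite{EM,OA1} and the theorem on the base \cite{OA2,Liu}, every irreducible hyperk\"ahler manifold with $b_2\ge5$ deforms to one fibered over $\PP^n$. Fu, Wang and Zheng used this to identify the manifolds with $b_2=23$ in dimensions $4$ and $6$ \cite{FWZ3}, building on \cite{DHMV}. They then proved that $b_2\le23$ in dimension at least $20$, with equality only for deformations of Hilbert schemes \cite{FWZ2}.

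We owe our framework to \cite{FWZ2}. There the fibration is restricted to a line, a root system is found among its sections, and a surface is built by evaluating these sections. The argument stops at dimension $20$ because of the root systems $E_6$, $E_7$, $E_8$. The assumption $b_2\ge23$ supplies the roots, and it leaves only one family of Prym fibrations to exclude. The report \cite{JS} outlines a related approach by the Radon transform. It treats Prym fibrations by Riemann--Roch and by non-saturated lattices of vanishing cycles, and the latter tool is also used in \cite{FWZ2}. We use both ideas, but no statement of \cite{JS}.

\bigskip

In this paper we answer the question for all manifolds with $b_2\ge7$, a range which contains every known example. Above dimension $10$, they all belong to Beauville's series. O'Grady's tenfold shows that the bound on the dimension is sharp. We prove nothing about manifolds with $b_2\le6$, or about dimensions up to $10$.

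\section{Main results}

\begin{theorem}\label{main}
Let $X$ be an irreducible hyperk\"ahler manifold of dimension $2n>10$ with $b_2(X)\ge7$. Then $X$ is deformation equivalent to the Hilbert scheme of $n$ points on a $K3$ surface or to a generalized Kummer variety.
\end{theorem}

In particular $b_2(X)$ is $7$ or $23$. Moreover, no singular variety of dimension greater than $10$, of whatever origin, has a hyperk\"ahler resolution of a new type with $b_2\ge7$.

The proof has three steps. We first show that a suitable Lagrangian fibration on a deformation of $X$ is isogenous to a family of Jacobians or Prym varieties of curves on a symplectic surface. The new point here is the exclusion of the exceptional root systems. Each of them forces the polarization of the fibers to have large degree, while an inequality for $\sqrt{\operatorname{td}_X}$ forces this degree to be small. In the second step, Jacobians lead to moduli spaces of sheaves, and the results of \cite{KLS} apply. In the third step we show that no fibration isogenous to a family of Prym varieties can occur. Singular varieties of this kind do exist \cite{MT,ASF,BCG}, so this step must use the smoothness of $X$.

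Section~\ref{line.sec} sets up the lattices attached to a line in the base. The first step occupies Sections~\ref{root.sec} and~\ref{surf.sec}, the second ends Section~\ref{surf.sec}, and the third is Section~\ref{prym.sec}. The proofs of Propositions~\ref{nonlin} and~\ref{volume} use different methods and are deferred to Section~\ref{last.sec}.

\section{Sections over a line}\label{line.sec}

\subsection{Generalities on Lagrangian fibrations.}
Let $X$ be as in Theorem~\ref{main}, so that $n\ge6$. Let $\sigma$ be the symplectic form and $q$ the Beauville--Bogomolov form, and put $h=b_2-2\ge5$. By Meyer's theorem and weak approximation, there is a primitive isotropic class $L\in H^2(X,\Z)$ such that
\begin{equation}\label{min}
q(v,H^2(X,\Z))\subset q(L,H^2(X,\Z))\,\Z_2\quad\text{for all isotropic }v\in H^2(X,\Z_2).
\end{equation}
As in \cite[Proposition 2.1]{FWZ1}, we deform $X$ to a very general projective manifold of Picard number $2$ with a Lagrangian fibration $f:X\to\PP^n$ defined by a multiple of $L$. The transcendental part $\Ht\subset H^2(X,\Q)$ has dimension $h$ and Hodge group $SO(\Ht)$.

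Let $P^\circ\subset\PP^n$ be the set of regular values and $\Delta$ the discriminant divisor. Let $A\to P^\circ$ be the abelian scheme of translations, $V$ its first integral homology, and $\Gamma$ the monodromy group of $V$. For a general line $\ell$, let $j:\ell^\circ=\ell\cap P^\circ\to\ell$ be the inclusion and $\tau_s$ the monodromy at $s\in\ell\cap\Delta$. We recall the following from \cite[\S\S2,4]{FWZ1}, \cite[\S2]{FWZ2}, \cite{KOS} and \cite{Kim}.

\begin{prop}\label{facts}
\begin{enumerate}
\item The preimage of each component of $\Delta$ is reduced and irreducible. The fiber $X_s$ has Kodaira type I, II, III or IV. In type I, $\tau_s$ is a transvection. In the other types $\rk(\tau_s-1)=2$, and $\tau_s$ has order $6,4,3$. Over $\ell$, the smooth locus of $f$ is a torsor under the N\'eron model of $A$, whose Lie algebra is $\Omega^1_{\PP^n}|_\ell$.
\item The group $\Gamma$ is Zariski dense in $Sp(V_\Q)$.
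\item The form $\sigma$ identifies $T_{\PP^n}$ with the Hodge bundle of the Deligne extension with residues in $(-1,0]$. Its exponents at $s$ are $\gamma-1,0,\dots,0$, where $\gamma=1,\frac56,\frac34,\frac23$ in the four types.
\item We have $IH^1(\PP^n,V_\Q)=\Ht$ and $H^1(\ell,j_*V_\Q)=\Ht\oplus M$, where $M$ consists of Hodge classes. As $\ell$ varies, $M$ has finite monodromy group $W$ with $M^W=0$, and $M$ is zero or absolutely irreducible. If $r=\dim M$ and $\kappa=\sum_s\rk(\tau_s-1)$, then $\kappa=4n+h+r$.\qed
\end{enumerate}
\end{prop}

We have $f^*\calo(1)=L$. Indeed, the sheaves $R^if_*L$ are torsion-free by Koll\'ar's theorem, and $\chi(L)=n+1\ne0$. So $L$ is trivial on the general fiber, and by (i) it is a pullback.

Let $V_s\subset V$ be the saturation of $(\tau_s-1)V$. The components of $X_s$ form a torsor under $\Phi_s=V_s/(\tau_s-1)V$. By (i) they are permuted transitively as $s$ moves in $\Delta$. Let $P'$ be the union of $P^\circ$ with a small dense open subset of $\Delta$. Its complement has codimension at least $2$.

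\begin{lemma}\label{span}
The lattices $V_s$ generate $V$. After a deformation which preserves $A$ and the properties above, $f$ has a section over the general line.
\end{lemma}

\begin{proof}
The map $V\to H_1(X_s,\Z)$ is onto, and its kernel lies between $(\tau_s-1)V$ and $V_s$. So a character $V\to\Z/N$ which kills all the $V_s$ is a section of $R^1f_*\Z/N$ over $P'$. The space $f^{-1}(P')$ is simply connected, and $f^*$ is injective on $H^2(P',\Z/N)$ because $L$ is primitive. By the Leray spectral sequence, the character is zero.

The obstruction to joining local sections at the points $s$ into a continuous section over $\ell$ lies in $V/\sum V_s=0$. The components met by such a section form a topologically trivial torsor under $\Omega^1_{\PP^n}|_\ell/j_*V$. Its class comes from $H^1(\ell,\Omega^1_{\PP^n}|_\ell)=H^1(\PP^n,\Omega^1)$, so a Shafarevich--Tate twist of $X$ kills it. This twist is a K\"ahler deformation of $X$, locally isomorphic to $X$ over $\PP^n$ \cite{AR,SV}. It contains a rational curve of degree $1$ for $L$, so it is projective of Picard number $2$. The curve moves in a family of dimension at least $2n-2$. It is rigid over $\ell$, since $H^0(\Omega^1_{\PP^n}|_\ell)=0$. Hence it deforms to the general line.
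\end{proof}

Let $X'$ be a torsor under an abelian scheme isogenous to $A$, and let $\xi$ be a section of $X'$ over the geometric generic line. We define the {\em class} $\lambda\in M$ of $\xi$ as the average of the classes of $\xi-\xi'$, over the Galois conjugates $\xi'$ of $\xi$. Then $g\xi-\xi$ has class $g\lambda-\lambda$.

\begin{lemma}\label{torsor}
If $\lambda=0$, then $X'$ has a rational section over $\PP^n$.
\end{lemma}

\begin{proof}
The conjugates of $\xi$ differ by torsion sections, which are defined over $P^\circ$. So the quotient of $X'$ by these sections has a point over the function field of the variety of pointed lines. This field is purely transcendental over $\C(\PP^n)$, so the point is a rational section over $\PP^n$. Its preimage in $X'$ is a cover of $\PP^n$ which splits over a general line. Such a cover is trivial.
\end{proof}

\subsection{Lattices.}
Let $\theta$ be a positive rational multiple of the polarization of $V_\Q$; its scale will be chosen later. Let $V^\theta\cong\Hom(V,\Z)$ be the lattice dual to $V$. Let $V_t\supset V$ be the lattice such that $V_t/V=(V_\Q/V)^\Gamma$ is the group of torsion sections. Put $c=\Pf(\theta,V)$.

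The cup product and $\theta$ give a form on $H^1(\ell,j_*V_\Q)$. Its negative is a scalar product $(\,,)$ on $M$. Let $\Pi$ be the group of classes in $H^1(\ell^\circ,V)$ which are torsion near every $s$, taken modulo its torsion subgroup $V_t/V$. Its dual is $\Pi^\vee=H^1(\ell,j_*V^\theta)$. We put
$$E=\Pi\cap M,\qquad\Lambda=\Pi^\vee\cap\Ht=(\Pi/E)^\vee.$$
By the theory of normal functions, $E$ is the group of sections of $A$ over $\ell^\circ$ modulo torsion.

Normalize $q$ so that $x\in H^2(X,\Q)$ restricts to $q(x,L)\theta$ on the fibers, and define $m$ by $q(L,H^2(X,\Z))=m\Z$. The letter $U$ denotes the hyperbolic plane.

\begin{lemma}\label{arith}
\begin{enumerate}
\item The lattice $\Lambda$ embeds isometrically into $L^\perp/L$, and $\int_Xx^{2n}=(2n-1)!!\,c\,q(x)^n$.
\item If $v\in\Lambda\otimes\Z_2$ is isotropic, then $q(v,\Lambda)\subset m\Z_2$.
\item If $\tau_s=1+w\,\theta(\delta,\cdot)\delta$ with $\delta$ primitive in $V$, then $m\in w\Z$.
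\item If $\Lambda\otimes\Z_2$ contains $U$ and $v_2(c)<n$, then $\Lambda\otimes\Z_2$ is integral and even.
\end{enumerate}
\end{lemma}

\begin{proof}
A cocycle of $\pi_1(\ell^\circ)$ in $V^\theta$ descends to $\pi_1(P^\circ)$ as soon as a multiple of it does. So $\Lambda\subset H^1(P',R^1f_*\Z)$. The obstruction to lifting a class to $H^2(X,\Z)$ is torsion and lies in the free group $H^3(P',\Z)$, so it vanishes. The Fujiki relation for $H^nL^n$ and $xyH^{n-1}L^{n-1}$, with $H$ ample, gives the rest of (i). Then (ii) follows from \eqref{min}.

For (iii), let $e=\theta(\delta,y)$ generate $\theta(\delta,V)$. The torus spanned by $\delta$ and $y$ is homologous to a sum of $|\Phi_s|=|we|$ rational curves, one in each component of $X_s$. These curves are homologous to each other in $X$. Hence $we$ divides $me$.

For (iv), part (i) shows that $q(x)\in\Z_2$ for all $x$. If one value is odd, then by adding vectors of $U$ we obtain all values in $\Z_2$. The integer $\int e^x\operatorname{td}_X$ is a polynomial in $q(x)$ with leading coefficient $c/(2^nn!)$. Its $n$-th finite difference $c/2^n$ would then lie in $\Z_2$.
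\end{proof}

\section{The root system}\label{root.sec}

\subsection{Roots and evaluation maps.}

\begin{prop}\label{nonlin}
The divisor $\Delta$ is not a union of hyperplanes.
\end{prop}

We prove this in Section~\ref{last.sec}. Let $g\in W$ be the monodromy around the lines tangent to a non-linear component of $\Delta$. By the Thom--Sebastiani theorem, the local vanishing space is $V_s\otimes\Q$ with monodromy $-\tau_s$. So $g$ is a reflection in type I, and a rotation of a plane, of order $3$, $4$ or $6$, in the other types. In particular $M\neq0$.

Fix one such component, and let $E_g=\Pi\cap(g-1)M$. Then $\Pi$ projects into $(g-1)^{-1}E_g$. In the rotation case $E_g$ is a hexagonal or square lattice. It follows in all cases that the reflections in the shortest vectors of $E_g$ preserve $\Pi$. These vectors and their conjugates generate a simply laced root system $R\subset E$. It spans $M$, and $W$ permutes its $N$ irreducible components transitively. In this section we scale $\theta$ so that the roots have square $2$. Then $R\subset\Pi\cap\Pi^\vee$.

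Fix a very general $b\in\PP^n$. Let $Y$ be the normal $W$-cover of the space $\PP^{n-1}$ of lines through $b$. Let $\zeta$ be its hyperplane class, and normalize integrals by $\int\zeta^{n-1}=1$. We use two facts from \cite[Lemmas 3.1--3.3, Proposition 3.5]{FWZ2}.
\begin{itemize}
\item The variety $Y$ is irreducible. Evaluation at $b$ gives morphisms $\nu_\lambda:Y\to V_\R/V_t$ for $\lambda\in E$. They are additive, equivariant, and non-constant for $\lambda\ne0$.
\item As $b$ varies, $IH^3(\PP^{n-1},M)$ is a summand of the sum of $V_\Q$ and a constant local system.
\end{itemize}

The {\em rank} of $\lambda\in M$ is the dimension of $\nu_\lambda(Y)$, after clearing denominators. For $a\in V_\C^*$ put $a_\lambda=\nu_\lambda^*a$; this is linear in $\lambda$. We multiply these classes on a resolution of $Y$. Let $\langle\,,\rangle$ be the form dual to $\theta$, and let $a^1,a^{1*},\dots,a^n,a^{n*}$ be a symplectic basis. By Proposition~\ref{facts}(ii),
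$$\mu_i(\lambda):=\int a^1_\lambda a^{1*}_\lambda\cdots a^i_\lambda a^{i*}_\lambda\,\zeta^{n-1-i}=\frac{(n-i)!}{n!}\int(\nu_\lambda^*\theta)^i\zeta^{n-1-i}.$$
Thus $\mu_i(\lambda)$ is positive if $\lambda$ has rank at least $i$, and zero otherwise. The Hodge index theorem gives
\begin{equation}\label{concave}
(n-i)\,\mu_{i-1}\mu_{i+1}\le(n-i+1)\,\mu_i^2.
\end{equation}

\begin{lemma}\label{cup}
\begin{enumerate}
\item If $e$ runs over an orthonormal basis of $M_\R$, then $\sum_ea_ea'_e=\langle a,a'\rangle\zeta$.
\item Let $\psi:M\to M^{\otimes3}$ be $W$-equivariant. Then the product $(a\otimes a'\otimes a'')_{\psi(\lambda)}$ is a linear combination, with constant coefficients, of $\langle a,a'\rangle\zeta a''_\lambda$ and its two cyclic permutations.
\item If $W'\subset W$ fixes pointwise a subvariety of $Y$ of dimension $d$, then $\dim M^{W'}\ge d$.
\end{enumerate}
\end{lemma}

\begin{proof}
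The sum in (i) is $W$-invariant, so it is a multiple of $\zeta$ in $H^2(Y)$. By $\Gamma$-invariance the coefficient is proportional to $\langle a,a'\rangle$. To find the factor, blow up $b$ in a general plane through $b$. The group $IH^2$ of this ruled surface with coefficients in $V_\Q$ is $IH^1(\PP^1,M)$, where $\PP^1$ is the pencil of lines. Restriction to the exceptional curve is the map $IH^1(\PP^1,M)\to V_\Q$ induced by evaluation at $b$. So the Gysin map sends $v$ to $\pm\sum_ee\otimes\theta(v,\cdot)_e$. The exceptional curve has square $-1$, so the Gysin map preserves the pairings up to sign. The factor is positive, hence equal to $1$.

The classes in (ii) lie in the $M$-isotypic part of $IH^3(Y)$. The group $Sp(V_\Q)$ has no invariants in a third tensor power. So these classes lie in the single copy of $V_\Q$, which consists of the classes $\zeta a_\lambda$.

For (iii), apply (i) to $a$ and $\bar a$ with $a$ holomorphic. On the subvariety, $\zeta$ becomes a sum of $\dim M^{W'}$ terms of square zero.
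\end{proof}

The first assertion of the next lemma is the cup product argument of \cite{FWZ2}. We include a proof because we need the recursion.

\begin{lemma}\label{laplace}
Suppose that no vector of $M$ has rank one. Let $M_1$ be the span of a component of $R$. Then this component has type $E_6$, $E_7$ or $E_8$, and $\dim M_1\ge n-1$. On $M_1$ we have
$$\nabla^2\mu_1=2/N,\qquad\nabla^2\mu_i=2i\varepsilon\,\mu_{i-1}\quad(2\le i\le n-1),$$
where $0<\varepsilon\le1/N$, and $\varepsilon=1$ if $N=1$.
\end{lemma}

\begin{proof}
By assumption $\mu_2(\lambda)>0$ for all $\lambda\neq0$ in $M$. So $\zeta a_\lambda a'_\lambda\ne0$ whenever $a,a'$ are independent and orthogonal.

Put $G(a,a')=\sum a_ea'_e$, summed over an orthonormal basis of $M_1\otimes\R$. For $\lambda\in M_1$, Lemma~\ref{cup}(ii) gives
$$G(a,a')a''_\lambda=\zeta\bigl(\varepsilon\langle a,a'\rangle a''+\varepsilon'\langle a,a''\rangle a'-\varepsilon'\langle a',a''\rangle a\bigr)_\lambda.$$
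Multiplying by $a''_\lambda$, we find $\varepsilon'=0$. The recursion follows, and $\varepsilon>0$ because $\mu_2$ has positive average on the sphere. Take $a$ holomorphic, and let $\omega$ be the nef class $G(a,\bar a)/\langle a,\bar a\rangle$. Then $\int\omega\zeta^{n-2}=1/N$ and $\omega^2=\varepsilon\omega\zeta$. The Hodge index theorem gives $\varepsilon\le1/N$. Also $\omega^{n-1}\ne0$. So the forms $a_\lambda$, $\lambda\in M_1$, span the cotangent space at a general point of $Y$, and $\dim M_1\ge n-1\ge5$.

Let $a,a^*$ and $a',a'^*$ be orthogonal hyperbolic pairs. In type $D$, the stabilizer of $M_1$ permutes the coordinate vectors $\pm e$. Take $\psi(e)=e^{\otimes3}$. We get $a_ea^*_ea'_e=t\zeta a'_e$ for a constant $t$. Multiplying by $a_e$ gives $t=0$. Then $\mu_2(e)=0$, which is excluded.

In type $A$, let $e_i$ be the standard weights, with $\sum e_i=0$. Write $a_i$ for $a_{e_i}$, and put $\alpha=e_i-e_j$. Taking $\psi(\alpha)=e_i^{\otimes3}-e_j^{\otimes3}$, we get
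$$a_ia_i^*a'_i-a_ja_j^*a'_j=t\zeta a'_\alpha.$$
If $t=0$, then $\sum_ia_ia_i^*a'_ia'^*_i=0$ because $\sum_i a'^*_i=0$, and so $\mu_2(e_i)=0$. If $t\ne0$, multiply by $a_ia_j$. We find that the $3$-form $a'_\alpha\wedge a_\alpha\wedge a_i$ vanishes for all holomorphic $a,a'$. When the roots have rank at least $3$, this makes all the $a_i$ proportional at a general point. When they have rank $2$, it makes the forms $a_i$, for fixed $i$ and varying $a$, span the same plane for every $i$. Both alternatives contradict $\omega^{n-1}\neq0$.
\end{proof}

\subsection{The exceptional root systems.}
The following bound is also proved in Section~\ref{last.sec}.

\begin{prop}\label{volume}
Let $6\le n\le9$. Put $u=|V_t/V|/c$ and $\varpi=\prod_{i=1}^{n-1}\frac{h+2+i}{h+2+2i}$. Then
$$c^{1-(2n+h)/\kappa}\,u^{2n/\kappa}\le\frac{(n+1)!}{\varpi}\Bigl(\frac{12}\kappa\Bigr)^n(\det E)^{n/\kappa}.$$
\end{prop}

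\begin{prop}\label{rankone}
Some vector of $M$ has rank one.
\end{prop}

\begin{proof}
Suppose not. Then Lemma~\ref{laplace} applies, and $n\le9$. Let $Q\subset E\subset P$ be the root and weight lattices of $R$.

{\em Step 1: linear relations.} Let $\alpha\in M_1$ be a root. For $E_6$ and $E_7$, let $\lambda\in M_1$ be a minuscule weight. The element $g$ is now a reflection or the rotation of order $3$ of a subsystem $A_2$. So each generating reflection moves a root or a minuscule weight as some element of $\pm W$ does. Hence we may average $\mu_i$ over the Weyl group without changing its values at $\alpha$ and $\lambda$. Put
$$y_i=n_\alpha N\varepsilon^{1-i}\mu_i(\alpha),\qquad z_i=n_\lambda N\varepsilon^{1-i}\mu_i(\lambda),$$
where $n_\alpha=72,126,240$ and $n_\lambda=54,56$.

Lemma~\ref{laplace} determines the averaged $\mu_1,\dots,\mu_5$ up to invariant harmonic polynomials of even degree at most $10$. For $E_8$ there is one such polynomial, of degree $8$. For $E_6$ and $E_7$ there is one in each degree $6,8,10$, namely the sum of the zonal harmonics centered at the minuscule weights. The ratios of their values at $\alpha/|\alpha|$ and at $\lambda/|\lambda|$ are $-\frac23,\frac43,-\frac8{27}$ for $E_6$, and $-\frac38,\frac{45}{32},-\frac{27}{128}$ for $E_7$. Eliminating the unknown coefficients, we obtain $z_1=12$, $z_2=2$ and
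$$\begin{array}{c|c|c|c|c}
&y_2&y_3&y_4&y_5\\\hline
E_6&6&2-3z_3&1-4z_3+9z_4&\frac13(1-5z_3+15z_4-9z_5)\\
E_7&8&2-2z_3&1-4z_3+10z_4&\frac13(1-5z_3+15z_4-6z_5)\\
E_8&12&2&y_4&\frac1{12}(5y_4-1)
\end{array}$$
By \eqref{concave} we have $z_3\le\frac5{12}$, $z_4\le\frac23z_3^2$ and $y_4\le\frac43y_3^2/y_2$.

{\em Step 2: integrality.} Put $V_1=V_t\cap V^\theta$. Since $Q\subset\Pi\cap\Pi^\vee$, the elements of $Q$ give sections of both $V_\R/V_t$ and $V_\R/V^\theta$. These agree in the common quotient, because $Q$ has no $W$-coinvariants. So evaluation is an equivariant map $Y\to\Hom(Q,A_1)$, where $A_1=V_\R/V_1$.

Suppose that $R=E_6$ or $E_7$. We claim that $\nu_\lambda$ lifts to a map $Y/W_\lambda\to V_\R/V_2$, where $V_2=V_1$ for $E_6$ and $[V_2:V_1]\le2$ for $E_7$. Pull back the isogeny $\Hom(P,A_1)\to\Hom(Q,A_1)$ to $Y$, and take a component $Y'$. The Galois group of $Y'$ over $\PP^{n-1}$ maps to $\Hom(P/Q,A_1)\rtimes\operatorname{Aut}(P/Q)$. Let $I$ be the group of translations in the image. The required lift exists modulo $I$. An element which fixes both a point of $Y'$ and a minuscule weight has trivial image.

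For $E_6$, if $I\ne0$ we get a triple cover of $\PP^{n-1}$. It is totally ramified along a subvariety of codimension at most $2$ \cite{GL}. By Lemma~\ref{cup}(iii), an inertia element there which maps to a non-zero translation acts through a parabolic subgroup of rank at most $3$. Every such subgroup fixes a minuscule weight, a contradiction. For $E_7$, if $|I|\ge4$, we similarly find an inertia group in codimension $2$ whose image in $I$ has order at least $4$. It acts through a parabolic subgroup of rank at most $4$. By inspection of the Dynkin diagram, every such subgroup has an orbit of minuscule weights whose length is not divisible by $4$. This is again a contradiction, and the claim follows.

Take $V_2$ minimal, and put $V_2=V_1$ for all other $R$. If $E=P$, then $V_2\subset V_t$. If $E=Q$, then $\lambda$ differs from an element of $\Pi^\vee$ by a class in $\Ht$, and so $V_2\subset V^\theta$.

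Let $d_1,\dots,d_n$ be the elementary divisors of $\langle\,,\rangle$ on $\Hom(V_2,\Z)$. They are positive rational numbers with $d_{i+1}/d_i\in\Z$. Put $D_i=d_1\cdots d_i$. Integrating integral classes over $Y/W_\alpha$ and $Y/W_\lambda$, we get
\begin{equation}\label{int}
\varepsilon^{i-1}D_iy_i\in\Z,\qquad\text{and}\quad D_iz_i\in\Z\ \text{ if }R=E_6,E_7.
\end{equation}

{\em Step 3: the size of $D_n$.} We have $D_n=1/\Pf(\theta,V_2)$. So $D_n\le c$ if $V_2\subset V^\theta$, and $D_n\le u$ if $V_2\subset V_t$. For $E_7$, one of these bounds may fail by a factor $2$. In every case Proposition~\ref{volume} gives
$$D_n^{1-h/\kappa}\le(n+1)!\,\varpi^{-1}(12/\kappa)^n\beta^{n/\kappa},$$
with $\beta=3,8,1$ for $R=E_6,E_7,E_8$, and $\beta=3^{r/6}$ for $N\ge2$. Hence $D_n<t^n$ as soon as
$$F=(n+1)!\,\varpi^{-1}\bigl(12/(t\kappa)\bigr)^n(\beta t^h)^{n/\kappa}<1.$$
Take $t=2$ for $N=1$, and $t=5^{1/3}$ for $N\ge2$. Raising $\kappa$ by one multiplies $\kappa^{-n}$ by at most $e^{-n/(\kappa+1)}$. It follows that $F$ decreases with $h$, and for $N\ge2$ also with $r$. For $h=5$, and $r=2\max(6,n-1)$ in the last column, $F$ is bounded above as follows.
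$$\begin{array}{c|cccc}
n&E_6&E_7&E_8&N\ge2\\\hline
6&0.97&0.95&0.56&0.90\\
7&0.95&0.92&0.53&0.98\\
8&&0.91&0.51&0.81\\
9&&&0.50&0.67
\end{array}$$
The $d_i$ increase, so $D_i<t^i$ for all $i$.

{\em Step 4: the contradiction.} Let $N\ge2$, so that $\varepsilon\le\frac12$. If $y_4>0$, then $y_4\le\frac89$ and \eqref{int} give $D_4\ge9>t^4$. If $y_4=0$, then $y_5=0$. The table then forces type $E_6$ with $z_3\ge\frac25$. So $0<y_3\le\frac45$ and $D_3\ge5=t^3$. Both are impossible.

Let $R=E_6$ or $E_7$. If $z_3=0$, then $\lambda$ has rank $2$. A root is a difference of two minuscule weights, so $y_5=0$, whereas the table gives $y_5=\frac13$. Hence $z_3>0$ and $D_3\ge\frac{12}5$. Since $2D_2\in\Z$, the numbers $d_2,d_3,\dots$ are integers. Now $D_6<64$ forces $d_3=d_4=2$ and $D_3=4$. So $z_3=\frac14$, and $z_4\le\frac1{24}$ must vanish. Then $y_5<0$, which is absurd.

Let $R=E_8$. Then $\frac15\le y_4\le\frac49$, so $D_4\ge\frac94$. Since $2D_3\in\Z$, the numbers $d_3,d_4,\dots$ are integers. As $D_4d_5^2<64$, we have $2\le d_5\le5$. So $d_5$ is a power of a prime $p$, and $y_4,y_5\in\Z[1/p]$. The possible values of $D_4$ are $4,8$ for $p=2$, then $3,\frac92$ for $p=3$, and $\frac52$ for $p=5$. They give respectively
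$$y_4=\tfrac14,\tfrac38;\quad\tfrac13,\tfrac29,\tfrac49;\quad\tfrac25,\qquad\qquad y_5=\tfrac1{48},\tfrac7{96};\quad\tfrac1{18},\tfrac1{108},\tfrac{11}{108};\quad\tfrac1{12}.$$
In no case does $y_5$ lie in $\Z[1/p]$.
\end{proof}

\section{The symplectic surface}\label{surf.sec}

\subsection{Construction.}
Let $\lambda$ have rank one. Its sections pull the symplectic form of $A$ back to a $2$-form on the $W$-cover of the Grassmannian of lines. This form vanishes on the lines through any given point. So at a line $\ell$ it is given by a quadratic form $q_\lambda$ on $\C^{n+1}/\ell$. For every $b\in\ell^\circ$, the form $q_\lambda$ is the differential of the evaluation map at $b$. Thus $q_\lambda$ is the square of the equation of a hyperplane $x\supset\ell$, and $x$ is the tangent direction of the curve $\nu_\lambda(Y)$.

The hyperplane $x$ is constant along the fibers of $\nu_\lambda$, for all $b\in\ell^\circ$. These fibers span a subspace of codimension $2$ in the tangent space of the Grassmannian. So $x$ describes a surface $T_0$ in the dual projective space. It is non-degenerate, because $A_b$ is simple. We write $b^\vee$ and $\ell^\vee$ for the linear spaces dual to $b$ and $\ell$.

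The spaces $\{\mu\in M:q_\mu\in\C x^2\}$ form a local system on the variety of pairs $\ell\subset x$. It is trivial along the lines of $x$ through a point $b$, since $\nu_\mu$ is constant there and determines $\mu$. By \cite[Lemma 3.1]{FWZ2}, a cover of a Grassmannian of lines stays irreducible over the lines through a general point. So the local system descends to an open subset of $T_0$. Let $\rho$ be an irreducible complex constituent of it.

Evaluation maps the homology of $T_0\cap b^\vee$ with coefficients in $\rho$ onto $V_\C$. The Radon transform is an equivalence modulo constant sheaves \cite{Bry}. So $V_\C$ is the vanishing cohomology of the hyperplane sections, and $\rho\cong\bar\rho$. The decomposition theorem for the universal hyperplane section gives, up to Tate twists,
\begin{equation}\label{radon}
IH^2(T_0,\rho)_{\rm prim}\cong\Ht\otimes\C,\qquad IH^1(T_0,\rho)\cong IH^2(\PP^n,V_\C).
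\end{equation}
Let $S$ be a smooth model of the cover defined by $\rho$, with hyperplane class $H$. We mark $\rho$-parts by a minus sign. By \eqref{radon}, $H^0(K_S)^-$ is spanned by one form $\sigma_S$. The residue sequence gives $h^0(K_S+H)^-=n+1$, so that
\begin{equation}\label{adjoint}
H^0(K_S+H)^-=\sigma_S\cdot\{\text{linear forms}\}.
\end{equation}

\begin{lemma}
The surface $T_0$ is not a cone, and $\rho$ has rank one.
\end{lemma}

\begin{proof}
Suppose that $T_0$ is a cone of degree $d\ge5$. Resolve it by a ruled surface $p:T'\to C_0$ with negative section $\Sigma$. Let $\mathcal E$ be the $\rho$-part of the direct image of $\omega_S$ on $T'$. Since $\sigma_S\ne0$, the system $\rho$ has no invariants on a ruling. So $R^1p_*\mathcal E=0$, and Koll\'ar's vanishing theorem gives $H^1(\mathcal E(H-\Sigma))=0$. By \eqref{adjoint}, $\chi(\mathcal E(H))-\chi(\mathcal E(H-\Sigma))\le1$. On the other hand $\rho\cong\bar\rho$, so $c_1(\mathcal E)/\rk\rho$ is $K_{T'}$ plus a boundary with coefficients at most $\frac12$. By Riemann--Roch the same difference is at least $(g(C_0)-1+d/2)\rk\rho>1$. So $T_0$ is not a cone.

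Now let $\ell^\vee$ become tangent to $T_0$, or meet the cuspidal edge if $T_0$ is developable. In both cases $\ell$ becomes tangent to a non-linear hypersurface. The monodromy $g$ interchanges two points $x,y\in T_0\cap\ell^\vee$. Since $\rho_x\cap\rho_y=0$, the map $g-1$ is injective on $\rho_x$. So $g$ is a reflection or a rotation, and $\rk\rho\le2$. If $\rk\rho=2$, then $g$ is a rotation of order at least $3$. In that case $(g-1)\rho_x=(g^2-1)\rho_x\subset\rho_x$, which is false.
\end{proof}

Let $\bar T$ be the normalization of $T_0$, let $\bar S\to\bar T$ be the normal cover defined by $\rho$, and take for $S$ the minimal resolution of $\bar S$. In the {\em Jacobian case} $\bar S=\bar T$. In the {\em Prym case} $\bar S\to\bar T$ is a double cover with involution $\iota$. Let $\wC\subset\bar S$ and $C\subset\bar T$ be general hyperplane sections.

\subsection{The canonical class.}
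The Hodge group of $H^3(X,\Q)$ contains $\operatorname{Spin}(\Ht)$, whose center acts non-trivially on every constituent \cite{GKLR}. Since $h\ge5$, \eqref{radon} shows that
\begin{equation}\label{spin}
H^1(S,\Q)^-\text{ has no Hodge substructure of dimension }2.
\end{equation}

\begin{lemma}\label{plus}
In the Prym case, $\dim H^1(S)^+\ge\dim H^1(S)^-$.
\end{lemma}

\begin{proof}
The graded pieces of $H^3(X)$ of perversity $1$ and $2$ have equal dimensions \cite{SY}. By the support theorem \cite{dCKS}, they are
$$IH^2(\PP^n,V)\oplus\bigoplus IH^1(\Delta_i,\chi_i)\quad\text{and}\quad IH^1(\PP^n,{\textstyle\bigwedge^2}V)\oplus\bigoplus IH^0(\Delta_i,\chi_i\otimes V'_i).$$
Here $\chi_i$ has finite monodromy, and $V'_i$ comes from the abelian part of the fibers over the component $\Delta_i$. Integrating $\sigma$ along invariant cycles gives holomorphic $1$-forms on the cover defined by $\chi_i$. This embeds one Hodge half of $IH^0(\Delta_i,\chi_i\otimes V'_i)$ into $IH^{1,0}(\Delta_i,\chi_i)$. Hence $\dim IH^1(\PP^n,V\otimes V)\ge\dim H^1(S)^-$.

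Now let $\mathcal C\to P^\circ$ be the family of the curves $\wC$. The space $IH^1(\PP^n,V\otimes V)$ is a quotient of the part of $W_3H^3(\mathcal C\times_{P^\circ}\mathcal C)$ which is anti-invariant in both factors. Remove the diagonal, the graph of $\iota$ and a subset of codimension $2$. What remains is open in a projective bundle over an open subset of $S\times S$. So this part is spanned by Gysin images of $H^1(S)^+$ and by products of classes in $H^2(S)^-$ and $H^1(S)^-$. The products map to zero, because $H^1(S)^-$ has no component in the vanishing cohomology.
\end{proof}

\begin{prop}
The surface $S$ is a $K3$ surface or an abelian surface. In the Prym case it is a $K3$ surface.
\end{prop}

\begin{proof}
It suffices to show that $K_S\cdot H=0$. Then $K_S$ is effective and exceptional on a minimal resolution, so it is zero. An antisymplectic involution of an abelian surface would give $h\le4$. Suppose, then, that $\sigma_S$ vanishes on a curve of positive degree. By \eqref{adjoint}, so does all of $H^0(K_S+H)^-$.

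Assume first that $H^1(S)^-=0$. Let $\eta$ be the line bundle on $C$ which defines $\wC$, with $\eta=0$ in the Jacobian case. Then the complete system $|K_C+\eta|$ has a base point $p$, and its moving part maps $C$ birationally. So $\eta\ne0$ and $p-\eta$ is effective. Since $2\eta$ is the class of the reduced branch divisor, $C$ is hyperelliptic. But the moving part is contained in $|K_C|$, so it is not birational, a contradiction.

Assume now that $H^1(S)^-\ne0$, and let $\phi$ be the corresponding factor of the Albanese map. We show that $\phi$ contracts two kinds of curves.

First, $\phi$ contracts the curves of degree $0$. Indeed, on a blow-up of $S$, let $Z$ be the divisor defined by the ideal of a point of $T_0$. The class $H-Z$ is free, and it is big because $T_0$ is not a cone. By vanishing and \eqref{adjoint}, $h^0(\omega_Z(H-Z))^-\le1$. So the components of $Z$ carry at most one holomorphic form in the $\rho$-part, and \eqref{spin} applies.

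Second, $\phi$ contracts the curves which lie over rational curves of $\bar T$. This is clear in the Jacobian case. In the Prym case, Lemma~\ref{plus} gives an invariant $1$-form. Wedging with it maps $H^{1,0}(S)^-$ to $\C\sigma_S$. By the Castelnuovo--de Franchis theorem and \eqref{spin}, this form and all of $H^{1,0}(S)^-$ come from one pencil $S\to D$. The curve $D/\iota$ has positive genus, and the assertion follows.

The sections of $K_S+H$ fail to separate the orbit of a general point of the base curve. Take a minimal subset $Z$ of this orbit which imposes dependent conditions, of length $l\le2$. Since $\deg T_0\ge5$, Reider's theorem \cite{Rei} applies. It gives an effective divisor $G\supset Z$, invariant if $l=2$, with $H\cdot G=l$, $G^2=0$ and $\calo_G(H-G)\cong\calo_G(Z)$. The other cases in Reider's list cannot occur, because $Z$ is general and its points have the same image in $T_0$. A general hyperplane through this image cuts $Z$ on $G$, so $\calo_G(G)$ is trivial.

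By the two observations, $\phi$ contracts $G$. Hence $\phi$ factors through a pencil, and $G$ is a sum of full fibers. The general fiber then has degree at most $2$ and maps birationally into $T_0$. It is rational, which contradicts $\sigma_S\ne0$.
\end{proof}

We now describe the curve $\wC_s\subset\bar S$ for general $s$ in a component of $\Delta$. By the Kronecker--Castelnuovo theorem, its image in $\bar T$ is irreducible, unless $\bar T$ is a rational normal scroll and the image is a ruling plus a residual curve. None of these curves splits in $\bar S$. Indeed, a half would have square at most $H^2/4\le n$, and so would move in dimension at most $n/2+1$; this is too small, and the same count works for the residual curve. The rulings do not split because $S$ is not ruled.

\begin{lemma}\label{local}
At a singular point of $\bar S$, the local orbifold group, extended by $\iota$ if $\iota$ fixes the point, is conjugate into $O(2)$.
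\end{lemma}

\begin{proof}
By \eqref{radon}, the residues of the forms \eqref{adjoint} give the isomorphism of Proposition~\ref{facts}(iii). Let $t$ be the equation of a general hyperplane through the point. Since $\gamma\ge\frac23$, the form $|t|^{-2a}\sigma_S\wedge\bar\sigma_S$ is integrable for $a<\frac23$. So on the orbifold chart $\C^2$, the leading form of $t$ is a quadric or a cubic with distinct roots. A finite group with determinants $\pm1$ which preserves such a form lies in $O(2)$.
\end{proof}

\subsection{The lattice.}
We identify $V_\Q$ with the vanishing part of $H_1(\wC,\Q)^-$, and we now take for $\theta$ the intersection form. Put $V_0=V_\Q\cap H_1(\wC,\Z)$. Let $y\mapsto y^\sharp$ be the projection to $V_\Q$ in the Jacobian case, and the map $1-\iota$ in the Prym case. Put $V^\sharp=H_1(\wC,\Z)^\sharp$. Let $\tilde\delta$ be the vanishing cycle at a node of a general tangent hyperplane section. We scale the identification so that $\delta=\tilde\delta^\sharp$ is primitive in $V$.

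\begin{lemma}\label{sandwich}
We have $V\subset V_0$ and $V^\sharp\subset V_t$. The quotient of $X$ by $V_0/V$ is birational to a subtorsor of $\Pic^d(\mathcal C/P^\circ)$ for some $d$. Moreover,
\begin{equation}\label{neron}
V_s\subset(\tau_s-1)H_1(\wC,\Z)\quad\text{for all }s.
\end{equation}
\end{lemma}

\begin{proof}
The points $x\in\bar S$ over $\ell^\vee$ are sections of $\mathcal C$ over $\ell$. Let $[x]\in M$ be their classes, and put $\alpha^\vee=[x]-[y]$ for $y\ne x,\iota x$. Put $\alpha=\alpha^\vee$ in the Jacobian case and $\alpha=2\alpha^\vee$ in the Prym case. When $x$ and $y$ collide, the monodromy is the reflection with root $\alpha$ and coroot $\alpha^\vee$.

The cocycle of $\alpha$ takes the values $\pm\delta$ on two meridians and $0$ on the others, so $\alpha\in E$. At these meridians $\tau=1+w\theta(\delta,\cdot)\delta$, with $w=1$ and $w=\frac12$ in the two cases. So $\alpha^\vee=w\alpha$ lies in $\Pi^\vee$. The pair $(x,y)$ ranges over $\wC\times\wC$, so $\nu_\alpha$ maps first homology onto a lattice containing $V^\sharp$. Hence $V^\sharp\subset V_t$ and $wV^\sharp\subset V^\theta$. The second inclusion says that $V\subset V_0$.

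The class of a section of $X$ over $\ell$ is $W$-invariant modulo $E$. So it pairs integrally with the coroots. Every such vector is the class of a divisor supported on the points $x$. In the Prym case we can choose this divisor with norm $0$ or $\calo_C(1)$. If $S$ is abelian, we translate it by $\Pic^0(S)$ into a fixed fiber of the Albanese map. In each case the divisor lies in a subtorsor of $\Pic^d$ under $V_\R/V_0$. Lemma~\ref{torsor}, applied to the difference of the two torsors, gives the birational map.

The components of the total transform of $\wC_s$ in $S$ are not permuted as $s$ moves. So neither are the components of the N\'eron model of $\Pic^d$. The components of $X_s$ are permuted transitively. Hence $\Phi_s$ maps to zero in the component group of the Jacobian, which is \eqref{neron}.
\end{proof}

Torsion sections act birationally on $X$ and trivially on $H^2(X)$. So they are symplectic automorphisms.

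\begin{lemma}\label{refl}
Let $g_1,\dots,g_l$, with $l\le n$, be torsion sections of prime order $p$. Suppose that $g_i$ fixes a subvariety $Z_i$ of codimension $2$, and that the $f(Z_i)$ are distinct. Then the $g_i$ are linearly independent.
\end{lemma}

\begin{proof}
Take a $\Q$-factorial terminalization of $X/\langle g_1,\dots,g_l\rangle$. Choose an exceptional divisor $E_i$ over the image of each $Z_i$, and let $H'$ be the pullback of an ample class. For the Beauville--Bogomolov form, the $E_i$ and $H'$ are mutually orthogonal and have non-zero squares. The Fujiki relation \cite{BL} gives $E_1^2\cdots E_l^2H'^{2n-2l}\ne0$. So suitable translates of the $Z_i$ have a common point. There the $g_i$ are commuting symplectic reflections in distinct planes, and such reflections are independent.
\end{proof}

\begin{prop}\label{lattice}
If $S$ is abelian, then $V=V_0$. If $S$ is a $K3$ surface, then $V^\sharp\subset V\subset V_0$. In the Jacobian case $\bar S$ is smooth. In the Prym case $\bar T$ is smooth, and the branch curve has only nodes.
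\end{prop}

\begin{proof}
If $S$ is abelian, then $V_0=\sum(\tau_s-1)V^\sharp$ by Lefschetz theory, and this lies in $V$.

Let $S$ be a $K3$ surface. The group $G=(V^\sharp+V)/V$ consists of torsion sections. The surjection $H_1(\wC,\Z)\to G$ is $\Gamma$-invariant and kills $\tilde\delta$. So it factors through $H_1(\bar S_{\rm reg},\Z)$. Suppose that $G/pG$ has dimension $l>0$.

Let $n_p$ be the number of singular points whose local loops are non-trivial in $G/pG$. Each non-zero character of $G/pG$ defines a cover which is birational to a $K3$ or abelian surface. So it is ramified at $24/(p+1)$ points at least. Also $(p-1)n_p\le19$ and $n_2\le16$; see \cite{Nik}. Averaging over the characters and applying the Griesmer bound, we find
$$\begin{array}{lll}
p=2:&n_p\ge16(1-2^{-l}),&l\le5;\\
p=3:&n_p\ge9(1-3^{-l}),&l\le3;\\
p\ge5:&n_p\ge3,&l=1.
\end{array}$$
The local loops lie in the Milnor fiber of a hyperplane section. So each of these points gives a torsion section of order $p$ coming from $V_s\otimes\Q$, where $s$ lies on the dual hyperplane. This section fixes the singular locus of $X_s$. Distinct $\iota$-orbits give distinct hyperplanes, because $V_s\otimes\Q$ is irreducible under $\tau_s$. Lemma~\ref{refl} gives $l\ge\min(6,n_p/2)$, against the list. Hence $G=0$.

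Let $y$ be a local loop at a singular point. Now $y^\sharp\in V_s$. By \eqref{neron}, $y^\sharp$ is homologous to zero in a neighborhood of $\wC_s$ with the singular points removed. Since $\wC_s$ is irreducible, the first homology of the links injects into that of this neighborhood. In the Jacobian case this excludes all the points of Lemma~\ref{local}. In the Prym case it shows that $\iota$ fixes the point and acts trivially on the homology $\Z/k$ of the link. In a dihedral group this action is $-1$. So $k=2$, which gives a node of the branch curve on a smooth surface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} in the Jacobian case.]
Here $V=V_0$, and $S$ has Picard number one by \eqref{radon}. By Lemma~\ref{sandwich}, $X$ is birational to the moduli space of semistable sheaves on $S$ with a Mukai vector $v=(0,H,\chi)$, or to its Albanese fiber if $S$ is abelian.

Suppose that $v$ is not primitive. Since the dimension exceeds $10$, this space is singular, locally factorial and terminal \cite{KLS,PR}. Birational $\Q$-factorial terminal primitive symplectic varieties are locally trivially deformation equivalent \cite{BL}. This contradicts the smoothness of $X$. So $v$ is primitive. The space is then a deformation of a Hilbert scheme or of a generalized Kummer variety \cite{Yo}, and so is $X$ \cite{Hu}.
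\end{proof}

\section{Non-existence of smooth Prym fibrations}\label{prym.sec}

It remains to show that the Prym case does not occur. Let $\pi:S\to T=S/\iota$. The surface $T$ is the blow-up of $\bar T$ in the nodes of the branch curve. Let $B=\sum B_i\subset T$ be the smooth branch curve, and $R_i\subset S$ the curve over $B_i$. Put $b_i=C\cdot B_i\ge1$ and $2k=\sum b_i$, and let $g$ be the genus of $C$. Then
$$n=g+k-1,\qquad C^2=2g-2+k.$$
The system $|C|$ is complete by \eqref{adjoint}. By \eqref{radon}, $\iota$ acts trivially on $\Pic S$, and $N_-=H^2(S,\Z)^-$ has rank $h$. We identify $\Ht$ isometrically with $N_-\otimes\Q$.

We recall Nikulin's classification \cite{Nik}. If $B=\emptyset$, then $T$ is an Enriques surface. Otherwise $T$ is rational. Write $N_-^\vee/N_-=(\Z/2)^a$. One component $B_0$ has genus $g_0=(h-a)/2$, and the others are rational $(-4)$-curves. The one exception is $N_-=U^2\oplus E_8(2)$, where $B$ consists of two elliptic curves; there we put $g_0=1$. Since $h\ge5$, the lattices are as follows.
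\begin{itemize}
\item If $g_0=0$, then $N_-=I_{2,h-2}(2)$, which contains $U(2)^2$.
\item If $g_0=1$, then $N_-$ is $U\oplus I_{1,h-3}(2)$, $U(2)^2\oplus D_4$ or $U^2\oplus E_8(2)$.
\item If $g_0\ge2$, then $N_-$ contains $U$.
\end{itemize}

\subsection{Classes on the total space.}
If $k=0$, then $V^\sharp=V_0$. Let $k>0$. Then $V_0/V^\sharp$ is the group of even subsets of $C\cap B$, modulo the full set. The lift of an {\em arc} between two branch points maps to the pair of its ends. We have $\Pf(\theta,V_0)=2^g$ and $\Pf(\theta/2,V^\sharp)=2^{k-1}$.

Let $J$ be the set of those $i$ for which $b_i\ge2$, the curve $B_i$ maps birationally into $T_0$, and $V$ contains the arcs between points of $B_i$. The monodromy acts on these points as the full symmetric group, so one such arc suffices.

\begin{lemma}\label{arcs}
Let $k>0$. Suppose that $k\ge3$, or that $g_0\ge1$, or that all $b_i$ are even and $\theta$ is even on $V$. Then $V$ is generated by $V^\sharp$ and the arcs of the $B_i$ with $i\in J$. Some $B_i$ with $b_i\ge2$ maps birationally. If $g_0\ge1$, this holds for $B_0$, and $b_0\ge3$.
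\end{lemma}

\begin{proof}
Let $k\ge3$. Then $C$ is projectively normal, and $|C|$ embeds $\bar T$. There are three kinds of singular members $\wC_s$.
\begin{itemize}
\item For a hyperplane tangent to $\bar T$, we have $V_s=\Z\delta$.
\item For a hyperplane tangent to $B_i$, we have $\tau_s=1+\theta(\delta',\cdot)\delta'$ with $\delta'$ an arc. Here $V_s$ is generated by $\delta'$ or $2\delta'$.
\item For a hyperplane through a node, we have $\tau_s=1+2\theta(\delta'',\cdot)\delta''$, where the arc $\delta''$ joins the two branches. Here $V_s=2\Z\delta''$ by \eqref{neron}.
\end{itemize}
Lemma~\ref{span} gives the assertion.

Let $k\le2$. The birational system $|K_C+\eta|$ separates the two branch points if $k=1$. It identifies at most one pair of points if $k=2$. If $g_0\ge1$ and $b_0\le2$, then $|H|$ is hyperelliptic, which forces $g=0$ and $k>2$. So there is a component as claimed. Finally, $V_0/V^\sharp$ has order at most $4$. If this component has degree at least $3$, the monodromy acts irreducibly on $V_0/V^\sharp$. If it has degree $2$, a proper invariant subgroup is zero or generated by its arc.
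\end{proof}

\begin{lemma}\label{classes}
\begin{enumerate}
\item The lattice $\Lambda$ contains a sublattice of index at most $2$ in $N_-^\vee$, which contains $N_-$. If some $b_i$ is odd, then $\Lambda\supset N_-^\vee$.
\item In the situation of Lemma~\ref{arcs}, suppose that some $B_i$ with $i\notin J$ and $b_i\ge2$ maps birationally. Then $\Lambda\supset N_-^\vee$. If in addition the $B_i$ with $i\in J$ are rational, then $\Lambda\supset\frac12N_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
A class $x\in H^2(S,\Z)$ with $x\cdot H=0$ gives an element of $H^1(P^\circ,V^\theta)$. Rationally this is the projection of $x$ to $N_-^\vee$. Its restriction to the meridian at $s$ is a character of $\Phi_s$ which factors through the component group of the Jacobian. So it vanishes by \eqref{neron}, and the element lies in $\Lambda$. We may change $x\cdot H$ by adding invariant classes, such as $x+\iota x$ or $R_i$. This gives (i).

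For (ii), let $T^\circ=T\setminus\bigcup_{i\notin J}B_i$. Let $\mathcal Z$ be the sign local system of $\pi$, extended by zero over the remaining $B_i$. By Lemma~\ref{arcs}, the elements of $V$ are lifts of twisted chains in $C\cap T^\circ$ with ends on $B$. Also $H^2(C\cap T^\circ,\mathcal Z)=0$. So a class $y\in H^2(T^\circ,\mathcal Z)$ gives an element of $H^1(P^\circ,V^\theta)$, rationally equal to $\frac12\pi^*y$.

This element is trivial on the meridian at $s$ if $\Phi_s=0$. It is also trivial if every component of the singular member on $T$ meets $T\setminus T^\circ$ transversally somewhere, because then $y$ vanishes near that member. The second condition can fail in three ways. The hyperplane may be tangent to a conic $B_i$ with $i\notin J$. It may pass through a node with both branches in $J$. Or it may contain a ruling of a scroll, with $J\ne\emptyset$. In the first case $\theta(\delta',V)=2\Z$ and $V_s=2\Z\delta'$. In the other two, half the generator of $V_s$ has odd intersection with an arc in $V$. So $\Phi_s=0$ in all three cases, and $\frac12\pi^*y\in\Lambda$.

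Taking for $y$ the transfer of a class on $S$, we get $N_-^\vee$. Next, $\iota$ has fixed points, so every $x\in N_-$ lifts to the equivariant cohomology of $S$ with sign coefficients. The restriction of this lift to $R_i$ lies in $H^1(R_i,\Z/2)$. This group vanishes when $R_i$ is rational, so under the last assumption $x=\pi^*y$ for some $y$.
\end{proof}

\subsection{Reducible curves.}
The next lemma detects the singularities found in \cite{MT,ASF}, in a way which is insensitive to twisting.

\begin{lemma}\label{FS}
Let $k=0$ or $k\ge3$. No divisor $D+D'\in|C|$ on $T$ has all of the following properties.
\begin{enumerate}
\item The set $D\cap D'$ is finite and disjoint from $B$, and one of $D,D'$ is reduced.
\item Each of $D,D'$ contains a loop along which $\pi$ is non-trivial, lying in the smooth locus of $D+D'$ and away from $B$.
\item The divisor $D$ contains no $B_i$. The number $D\cdot B_i$ is even for $i\in J$, and zero for $i\notin J$.
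\end{enumerate}
\end{lemma}

\begin{proof}
Work over a small ball around the corresponding point $b\in\PP^n$. On the reduced divisor, draw small circles around the points of $D\cap D'$. They persist on the nearby curves $C$, and there they bound the part close to $D$. Each circle has two lifts to $\wC$. Choose one lift of each, and let $t$ be their sum.

The class $t$ is anti-invariant. Its image in $V_0/V^\sharp$ is the set of branch points close to $D$, so $t\in V$ by (iii). It is invariant under the local monodromy. Hence it defines a holomorphic $1$-form on the ball, and a vertical vector field on $X$ whose flow has period one. The circles are cores of annuli whose moduli tend to infinity. So the Hodge norm of $t$ tends to zero at $b$. This norm is the mean square length of the vector field on the fiber. Therefore the field has a zero on $X_b$, and the orbit $t$ is homologous to zero over the ball.

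An element of $V_0$ is the lift of a chain on $C$ with ends on $B$. Intersecting this chain with the two loops of (ii) defines a character $\chi:V_0\to\Z/2$. It kills the local lattices $V_s$, which are supported away from the loops. The class $t$ is the lift of a system of cuts which trivializes $\pi$ over the part close to $D$. So $\chi(t)=1$. As in Lemma~\ref{span}, $\chi$ extends to a class in $H^1(\,\cdot\,,\Z/2)$ over the complement of a subset of codimension $2$ in the ball. Since $X$ is smooth, it extends over the whole ball. This is a contradiction.
\end{proof}

A point where $D+D'$ is smooth and transversal to $B$ provides a loop as in (ii).

\begin{proof}[End of the proof of Theorem~\ref{main}.]
{\em Case 1: $B=\emptyset$.} The Enriques surface $T$ has no $(-2)$-curves. Choose a half-fiber $D$ with $C\cdot D\le\sqrt{C^2}$; see \cite{CD}. It is a smooth elliptic curve. We have $(C-D)^2\geq 2n-2\sqrt{2n}>0$, so $|C-D|$ contains a smooth irreducible curve $D'$. Both curves have connected preimages in $S$. This contradicts Lemma~\ref{FS}.

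\smallskip
{\em Case 2: $B\ne\emptyset$, and the $B_i$ with $i\in J$ are all rational.} We claim that $\Lambda\supset\frac12N_-$. For $g_0\ge1$ this is Lemma~\ref{classes}(ii). Let $g_0=0$, so that $\frac12N_-=N_-^\vee$. By Lemma~\ref{classes}(i) we may assume that all $b_i$ are even. A sublattice of index $2$ in $U^2$ contains $U$, so $\Lambda\supset U(\frac12)$. By Lemma~\ref{arith}(ii), $v_2(m)<0$. So $\theta$ is even on $V$, and $J=\emptyset$ by Lemma~\ref{arith}(iii). Now Lemma~\ref{classes}(ii) gives the claim.

Replace $\theta$ by $\theta/2$ for a moment. This doubles $q$. Then $\Lambda$ contains $N_-(\frac12)$, which contains $U$ and a vector of odd square. Lemma~\ref{arith}(iv) shows that $2^n$ divides $\Pf(\theta/2,V)=2^{k-1}/[V:V^\sharp]$. So $g=0$, the surface $\bar T$ is a scroll, and $V=V^\sharp=2V_0$.

Over the hyperplane dual to a node of the branch curve we now have $\Phi_s=\Z/2$. So the components of the fibers form a connected double cover of this hyperplane. Let $Z$ be a component of its branch divisor, and consider the lines through a general point $b$. The monodromy around those which meet $Z$ moves the sections of $X$. It cannot act by a torsion translation, since evaluation at $b$ extends over a divisor. So it acts non-trivially on $M$. But $M$ ramifies only where $\ell^\vee$ is tangent to $\bar T$ or meets $B$. As $b$ is general, $Z$ must be dual to a line in $B$. The branch divisor has even degree, so every node lies on two lines of $B$.

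One of these lines is the directrix, which meets the rest of $B$ in at most four points. Hence $T$ has Picard number at most $6$, and $g_0\ge2$. Returning to $\theta$, we get $\Lambda\supset U(\frac14)$ and $v_2(m)\le-2$. But Lemma~\ref{arith}(iii), applied to $\delta$, gives $m\in\frac12\Z$. This is a contradiction.

\smallskip
{\em Case 3: $g_0\ge1$ and $0\in J$.} Two arcs of $B_0$ have intersection number $1$, so $m\in\Z$. By Lemma~\ref{arith}(ii), isotropic vectors of $\Lambda\otimes\Z_2$ pair integrally with $\Lambda$. By Lemma~\ref{classes}(i), this excludes the last two lattices with $g_0=1$, which contain $U(2)^2$ over $\Z_2$. So $\Lambda\supset N_-\supset U$.

Suppose that $J$ misses a component. Then $\Lambda\supset N_-^\vee$ by Lemma~\ref{classes}. This excludes the remaining lattice with $g_0=1$. So $g_0\ge2$, and $K_T+B_0$ moves. Put $b'=\sum_{i\ge1}b_i$. Then $k-b'=C\cdot(K_T+B_0)>0$ and $[V_0:V]\le2^{b'-1}$. So $v_2(c)\le g+b'-1<n$, and Lemma~\ref{arith}(iv) gives $a=0$.

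Suppose that $J$ contains all the components, say $l+1$ of them. Then $[V_0:V]\le2^l$ and $2k\ge2l+3$. So again $v_2(c)<n$. Lemmas~\ref{arith}(iv) and~\ref{classes}(i) give $a\le2$, and they show that all $b_i$ are even if $a\ne0$.

In both cases $g_0\ge2$, and then $k\ge3$ by the Hodge index theorem. We now produce a divisor forbidden by Lemma~\ref{FS}.

{\em Let $a=0$.} Then $\Pic S$ is $U$ or $U\oplus E_8$. So $T$ is a conic bundle with fiber $F$ and section $B_1$, and the other rational $B_i$ lie in a fiber. The class $D=B_1+4F$ is free and orthogonal to all the rational $B_i$. We claim that $G=C-D-F$ is effective. This is clear if $T=\mathbb F_4$.

In the second case put $x=C\cdot2F$. The fixed curves in the fiber of type $II^*$ have multiplicities $2,4,6,2$, so $x\ge14$. Write $H=xR_1+(2x+b_1)\pi^*F+v$ with $v\in E_8$. Since $H$ is nef, $v/x$ lies in the fundamental alcove up to sign, and so $|v^2|\le x^2$. Hence $(\pi^*G)^2\ge2(x-2)^2-x^2>0$. Also $G\cdot B_i\ge0$ for all $i$, so Riemann--Roch proves the claim.

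Take $D$ general, and let $D'$ be a general fiber plus a member of $|G|$. Since $|B_0|$ is free, we may assume that this member does not contain $B_0$. This contradicts Lemma~\ref{FS}.

{\em Let $a=1$ or $2$.} Now $J$ contains all components, and all $b_i$ are even. No node has both branches on $B_0$, since its arc would lie in $V$, against \eqref{neron}. If $B=B_0$, then $T$ is $\PP^2$, $\mathbb F_0$ or $\mathbb F_1$. In that case $C$ is a sum of two non-zero free classes, and we take general members. If $g=0$, we take for $D$ two general rulings of the scroll. Then $|C-D|$ moves, and its fixed part on $\bar T$ is at most a line, which is not in $B$.

In the remaining cases take general divisors
$$D\in|K_T+B_0|,\qquad D'\in|C+K_T+B-B_0|.$$
The second system is non-empty and non-zero, since $g\ge1$ and $B\ne B_0$. It has degree $b_i-2\ge0$ on the rational $B_i$, and non-negative degree on every $(-1)$-curve. So it is nef. Both systems have even degree on every $B_i$. So $\pi^*D'$ has even degree on all of $\Pic S$, and it is free by Saint-Donat's theorem \cite{SD}. Anti-invariant sections vanish on the $R_i$, so $|D'|$ has no base point on $B$. Every curve of $T$ meets $B$. Hence $D'$ is reduced, transversal to $B$, and disjoint from $D\cap B$.

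The system $|D|$ cuts the canonical system on $B_0$. It remains to see that $D$ contains no rational $B_i$. By Nikulin's list, $\Pic S$ is the sum of $U$ and a root lattice. So $R_0$ is a trisection of an elliptic fibration, and it is not hyperelliptic unless $g_0=2$. Thus $|R_0|$ is birational onto a normal surface, or gives a double plane. The divisors $\pi^*D+\sum_{i\ge1}R_i$ are the hyperplane sections through one point. The general one contains the curves over this point with the multiplicities of the fundamental cycle.

Each of these curves is either some $R_i$, or meets exactly two of the $R_i$ and no other curve of the configuration. A branch vertex would therefore produce the affine diagram $\widetilde E_6$. So the configuration has type $A$, and the multiplicities are $1$. Thus $D$ contains no $B_i$, and Lemma~\ref{FS} gives the last contradiction.
\end{proof}

\section{The discriminant}\label{last.sec}

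Two proofs are still missing.

\begin{proof}[Proof of Proposition~\ref{nonlin}.]
Suppose that $\Delta$ is a union of hyperplanes, and let $\Delta_1=\{t=0\}$ be one of them. Integrating $\sigma$ along $\delta\in V_\C$ gives a closed multivalued $1$-form $\omega_\delta$ on $\PP^n\setminus\Delta$. By Proposition~\ref{facts}(iii), there is an eigenvector $\delta\in V_s\otimes\C$ such that
$$\omega_\delta=t^{\gamma-1}\bigl(\varphi\,dt+O(t)\bigr),$$
where $\varphi$ has no zeros on $\Delta_1$ away from the other hyperplanes. The monodromy along $\Delta_1$ preserves $V_s$ and commutes with $\tau_s$. So it multiplies $\varphi$ by roots of unity of order dividing $2,6,4,6$ in the four types. In homogeneous coordinates, therefore, $\varphi=\prod y_j^{-e_j}$. Here the $y_j$ are linear forms on $\Delta_1$, the $e_j$ have the denominators just listed, and $\sum e_j=\gamma$.

We claim that $e_j\ge0$. In type I, the Hamiltonian flow of $\varphi\,dt$ has period one. The covectors with this property do not accumulate to the zero section of $T^*\PP^n$, since the flows generate a smooth family of groups acting faithfully \cite[Theorem A]{dCKS}. So $\varphi$ has no zeros.

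In the other types consider the Hodge norm of $dt$. Its logarithm is plurisubharmonic off $\Delta$. It is locally bounded above, because the Hamiltonian vector field of $t$ is bounded. The function $\log\|dt\|-(1-\gamma)\log|t|$ is bounded above near the smooth points of $\Delta$, and it tends to $\mathrm{const}-\log|\varphi|$ on $\Delta_1$. So it extends plurisubharmonically, and $1/\varphi$ is locally bounded. This proves the claim.

It follows that at most five of the $e_j$ are non-zero. Since $\dim\Delta_1\ge5$, the corresponding $y_j$ have a common zero $z$. Under dilations centered at $z$, the form $\omega_\delta$ then has a non-zero homogeneous component of degree $0$.

On the other hand, take a path near $z$ and contract it to $z$ by these dilations. The integral of $\omega_\delta$ along the path is the integral of $\sigma$ over a $2$-chain. By Hardt's triviality theorem these chains can be chosen in a semialgebraic family. They converge to a chain in $X_z$, and $X_z$ is isotropic. So the integrals tend to zero, and all homogeneous components of $\omega_\delta$ have positive degree. This is a contradiction.
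\end{proof}

\begin{proof}[Proof of Proposition~\ref{volume}.]
{\em Step 1.} We refine Jiang's inequality $\int\sqrt{\operatorname{td}_X}<1$ \cite{Ji}; compare also \cite{BS}. Put $v=\sqrt{\operatorname{td}_X}$. There is a constant $\varrho>0$ such that
$$\int_X ve^x=\frac c{n!}\Bigl(\frac{q(x)}2+\varrho\Bigr)^n.$$
By \cite{Ta,Bec}, there is a vector $\tilde v$ of square $-2\varrho$ in $H^2(X,\Q)\oplus U$ with the following properties. Its stabilizer in the Looijenga--Lunts--Verbitsky algebra annihilates $v$. The projection $\bar v$ of $v$ to the subring generated by $H^2$ is the harmonic part of $\tilde v^n/n!$.

Take a K\"ahler class $\omega$ with $q(\omega)=2\varrho$. The difference of its two Lefschetz operators lies in the stabilizer. Since $v$ is a sum of classes of type $(2i,2i)$, it is fixed by the Hodge star. The star also fixes $v-\bar v$, so $\int(v-\bar v)^2\ge0$. In dimension $h+4$, passing to the harmonic part multiplies the square of $\tilde v^n$ by $\varpi$. Hence
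\begin{equation}\label{todd}
n+1=\int v^2\ge\int\bar v^2=\frac{c\,(2\varrho)^n\varpi}{n!}.
\end{equation}

{\em Step 2.} We compute $\varrho$ as in Sawon's formula \cite{Saw}. On $f^{-1}(\ell)$, the quotient of the tangent bundle by the characteristic foliation has rank $2$. The differential $df$ is a twisted section of it. Since $L^2=0$ there, the critical scheme represents $c_2(X)$. Its volume with respect to $\theta$ is $24c\varrho$.

In type I let $e_s$ generate $\theta(V_s,V)$. The critical scheme over $s$ consists of $|\Phi_s|$ abelian varieties of volume $c/e_s$. In types II, III, IV put $e_s=\Pf(\theta,V_s)$ and $l=1,2,3$. The critical scheme is then one abelian variety of volume $c/e_s$, with multiplicity $l+1$.

Let $\beta_s$ be the absolute determinant of the form $\theta((\tau_s-1)^{-1}x,y)$ on $V_s$. It equals $e_s/|\Phi_s|$ in type I and $e_s^2/l$ otherwise. So $s$ contributes at least $r_s\beta_s^{-1/r_s}$ to $24\varrho$, where $r_s=\rk V_s$. The inequality of the means gives
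\begin{equation}\label{means}
24\varrho\ge\kappa\Bigl(\prod\beta_s\Bigr)^{-1/\kappa}.
\end{equation}

{\em Step 3.} The lattice $\Pi$ is the middle cohomology, modulo torsion, of the standard complex $V\to\bigoplus V_s\to V$. By Lemma~\ref{span} there is no other cohomology. Poincar\'e duality is induced by a rational map to the dual complex. This map is $\theta$ at both ends. In the middle it is block triangular, with the forms of Step 2 on the diagonal. Comparing determinants, we get $|\det\Pi|=|V_t/V|^2c^{-4}\prod\beta_s$. Since $\Lambda=(\Pi/E)^\vee$, this reads
\begin{equation}\label{det}
\prod\beta_s=\frac{\det E}{|\det\Lambda|}\Bigl(\frac cu\Bigr)^2.
\end{equation}

{\em Step 4.} We claim that $c^h|\det\Lambda|^n$ is an integer. This number does not depend on the scale of $\theta$. So we fix a prime $p$ and make the form on $\Lambda\otimes\Z_p$ integral and primitive. If $q/2$ takes all values in $\Z_p$, then $c\in\Z_p$, by finite differences as in Lemma~\ref{arith}. Assume that it does not.

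If $p$ is odd, the unimodular Jordan block has rank at most $2$. So $v_p(\det\Lambda)\ge h-2\ge\frac35h$. Also $v_p(c)\ge-v_p((2n-1)!!)\ge-\frac35n$ for $6\le n\le9$. If $p=2$ and the lattice is odd, then $c\in\Z_2$ by Lemma~\ref{arith}(i). If $p=2$ and the lattice is even, the unimodular block is an anisotropic plane and there is no block of scale $2$. So $v_2(\det\Lambda)\ge2(h-2)\ge h$, while $v_2(c)\ge-n$. This proves the claim.

Thus $|\det\Lambda|\ge c^{-h/n}$. Substituting this into \eqref{det}, then into \eqref{means} and \eqref{todd}, we obtain the proposition.
\end{proof}

We end by indicating where the hypotheses enter. The bound $n\ge6$ makes the polynomial $\mu_5$ available. For $n=5$ the last column of the first table in Proposition~\ref{rankone} is absent. The solution $z_3=0$ for $E_6$ is then realized by O'Grady's tenfold, where the $27$ minuscule weights are the lines on a cubic surface. The bound $b_2\ge7$ is used in \eqref{spin}, in the numerical estimates, and in the list of lattices $N_-$. Removing either hypothesis would require further arguments.

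\begin{thebibliography}{DHMV}
\bibitem[AR]{AR} A. Abasheva, V. Rogov, {\em Shafarevich--Tate groups of holomorphic Lagrangian fibrations}, arXiv:2112.10921.
\bibitem[ASF]{ASF} E. Arbarello, G. Sacc\`a, A. Ferretti, {\em Relative Prym varieties associated to the double cover of an Enriques surface}, arXiv:1211.4268.
\bibitem[BL]{BL} B. Bakker, C. Lehn, {\em The global moduli theory of symplectic varieties}, J. Reine Angew. Math. 790 (2022).
\bibitem[Bea]{Bea} A. Beauville, {\em Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).
\bibitem[Bec]{Bec} T. Beckmann, {\em Atomic objects on hyper-K\"ahler manifolds}, J. Algebraic Geom. 34 (2025).
\bibitem[BS]{BS} T. Beckmann, J. Song, {\em Second Chern class and Fujiki constants of hyperk\"ahler manifolds}, arXiv:2201.07767.
\bibitem[BCG]{BCG} E. Brakkee, C. Camere, A. Grossi, L. Pertusi, G. Sacc\`a, S. Viktorova, {\em Irreducible symplectic varieties via relative Prym varieties}, arXiv:2404.03157.
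\bibitem[Bry]{Bry} J.-L. Brylinski, {\em Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).
\bibitem[CD]{CD} F. Cossec, I. Dolgachev, {\em Enriques surfaces I}, Birkh\"auser, 1989.
\bibitem[dCKS]{dCKS} M. A. de Cataldo, Y.-J. Kim, C. Schnell, {\em Meromorphic group actions and the support theorem for Lagrangian fibrations}, arXiv:2607.12312.
\bibitem[DHMV]{DHMV} O. Debarre, D. Huybrechts, E. Macr\`i, C. Voisin, {\em Computing Riemann--Roch polynomials and classifying hyper-K\"ahler fourfolds}, J. Amer. Math. Soc. 37 (2024).
\bibitem[EM]{EM} P. Engel, M. Mauri, {\em Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
\bibitem[FWZ1]{FWZ1} J. Fu, S. Wang, Z. Zheng, {\em A linear bound for the second Betti number of hyperk\"ahler manifolds}, arXiv:2611.39840.
\bibitem[FWZ2]{FWZ2} J. Fu, S. Wang, Z. Zheng, {\em The second Betti number of hyperk\"ahler manifolds in high dimensions}, arXiv:2612.20935.
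\bibitem[FWZ3]{FWZ3} J. Fu, S. Wang, Z. Zheng, {\em Hyperk\"ahler fourfolds with $b_2=23$ are of $K3^{[2]}$ type}, arXiv:2612.04197; {\em Hyperk\"ahler sixfolds with $b_2=23$ are of $K3^{[3]}$ type}, arXiv:2612.20921.
\bibitem[GL]{GL} T. Gaffney, R. Lazarsfeld, {\em On the ramification of branched coverings of $\PP^n$}, Invent. Math. 59 (1980).
\bibitem[GKLR]{GKLR} M. Green, Y.-J. Kim, R. Laza, C. Robles, {\em The LLV decomposition of hyper-K\"ahler cohomology}, Math. Ann. 382 (2022).
\bibitem[Hu]{Hu} D. Huybrechts, {\em Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999).
\bibitem[Ji]{Ji} C. Jiang, {\em Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds}, J. Algebraic Geom. 32 (2023).
\bibitem[JS]{JS} {\em Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.
\bibitem[KL]{KL} D. Kaledin, M. Lehn, {\em Local structure of hyperk\"ahler singularities in O'Grady's examples}, Mosc. Math. J. 7 (2007).
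\bibitem[KLS]{KLS} D. Kaledin, M. Lehn, C. Sorger, {\em Singular symplectic moduli spaces}, Invent. Math. 164 (2006).
\bibitem[Kim]{Kim} Y.-J. Kim, {\em The N\'eron model of a higher-dimensional Lagrangian fibration}, arXiv:2410.21193; {\em Kodaira-type classification of singular fibers of some minimal abelian fibrations}, arXiv:2603.02347.
\bibitem[KOS]{KOS} Y.-J. Kim, K. Oguiso, E. Shinder, {\em Obstructions for codimension one multiple fibers of Lagrangian and Calabi--Yau fibrations}, arXiv:2608.10102.
\bibitem[Liu]{Liu} Z. Liu, {\em Smoothness criterion for Fano orbifolds and bases of Lagrangian fibrations}, arXiv:2610.20496.
\bibitem[MT]{MT} D. Markushevich, A. Tikhomirov, {\em New symplectic V-manifolds of dimension four via the relative compactified Prymian}, arXiv:math/0703168.
\bibitem[Nik]{Nik} V. Nikulin, {\em On Kummer surfaces}, Math. USSR-Izv. 9 (1975); {\em Finite automorphism groups of K\"ahler $K3$ surfaces}, Trans. Moscow Math. Soc. 38 (1980); {\em Factor groups of groups of automorphisms of hyperbolic forms with respect to subgroups generated by $2$-reflections}, J. Soviet Math. 22 (1983).
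\bibitem[OG]{OG} K. O'Grady, {\em Desingularized moduli spaces of sheaves on a $K3$}, J. Reine Angew. Math. 512 (1999); {\em A new six-dimensional irreducible symplectic variety}, J. Algebraic Geom. 12 (2003).
\bibitem[OA1]{OA1} OpenAI, {\em The strong hyperk\"ahler SYZ conjecture}, preprint, 2026.
\bibitem[OA2]{OA2} OpenAI, {\em Projective-space bases of Lagrangian fibrations}, preprint, 2026.
\bibitem[PR]{PR} A. Perego, A. Rapagnetta, {\em Irreducible symplectic varieties from moduli spaces of sheaves on $K3$ and Abelian surfaces}, Algebr. Geom. 10 (2023).
\bibitem[Rei]{Rei} I. Reider, {\em Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. 127 (1988).
\bibitem[SD]{SD} B. Saint-Donat, {\em Projective models of $K3$ surfaces}, Amer. J. Math. 96 (1974).
\bibitem[Saw]{Saw} J. Sawon, {\em On the discriminant locus of a Lagrangian fibration}, Math. Ann. 341 (2008).
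\bibitem[SY]{SY} J. Shen, Q. Yin, {\em Topology of Lagrangian fibrations and Hodge theory of hyper-K\"ahler manifolds}, Duke Math. J. 171 (2022).
\bibitem[SV]{SV} A. Soldatenkov, M. Verbitsky, {\em Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations}, arXiv:2407.07867.
\bibitem[Ta]{Ta} L. Taelman, {\em Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).
\bibitem[Yo]{Yo} K. Yoshioka, {\em Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).
\end{thebibliography}

\end{document}
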